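\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\be}{\mathbf e}
\newcommand{\sD}{\mathsf D}
\newcommand{\sN}{\mathsf N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ep}{\epsilon}
\newcommand{\vr}{\varrho}

\begin{document}
\title{Blow up from smooth data for 2D water waves}
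\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the 2D irrotational water wave equation, in infinite depth and without surface tension, can lose regularity in finite time. For every value $g\ge0$ of gravity we construct real analytic initial data, of finite energy and lying in all Sobolev spaces, for which the curvature and the velocity gradient blow up while the interface stays uniformly chord arc. At the blow up time the interface has a corner of angle close to $120^\circ$, possibly twisted into a very slowly winding spiral.

The blow up is asymptotically self-similar. We obtain analytic profiles by gluing the crest of the almost highest wave into the Stokes corner flow, and we show that they are stable with finite codimension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study an ideal irrotational fluid of unit density which occupies an infinitely deep region $\Omega(t)\subset\C$ below a vacuum. The interface $\partial\Omega(t)$ is asymptotic to the real line, gravity is $-ig$ with $g\ge0$, and there is no surface tension. The velocity $u$ and the pressure $P$ solve
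\begin{equation}\label{euler}
\begin{aligned}
&u_t+(u\cdot\nabla)u=-ig-\nabla P,\quad \operatorname{div}u=\operatorname{curl}u=0&&\text{in }\Omega(t),\\
&P=0,\quad \partial\Omega(t)\text{ moves with the velocity }u&&\text{on }\partial\Omega(t),
\end{aligned}
\end{equation}
and the fluid is at rest at infinity.

For $g>0$, Wu \cite{Wu97} proved local wellposedness for large Sobolev data, and small localized data give global solutions \cite{IP15,AD15}. Large solutions can break down. In the splash singularity of Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG13} (see also \cite{CS14}) the interface touches itself, but the solution stays smooth in conformal coordinates. In the cavity collapse studied by Luo and Yang \cite{LY26}, a whole component of the boundary degenerates.

A second group of results concerns interfaces which are singular from the start. Wu \cite{Wu12} found self-similar solutions with a crest, and Kinsey and Wu \cite{KW18} and Wu \cite{Wu19} developed a local theory which allows corners and cusps. Agrawal \cite{Ag23} made this theory uniform in gravity and gave a scaling invariant blow up criterion. He also showed that a drop with two corners can blow up in finite time. C\'ordoba, Enciso and Grubic \cite{CEG23} proved blow up for another class of angled crested data. Both proofs rely on the initial corners, and it is pointed out in \cite{Ag23} that the argument there does not readily extend to smooth solutions.

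This leaves the basic question of whether a smooth solution can lose regularity without touching itself. Liu and Pego \cite{LP21} survey the problem and give numerical evidence for unstable self-similar corner formation. Fontelos and de la Hoz \cite{FH10} proposed a singularity shaped like a logarithmic spiral. With surface tension, Carballeira, Castro-L\'opez, Garc\'ia-Ju\'arez, G\'omez-Serrano and Pasquariello \cite{CCGGP26} recently constructed locally smooth self-similar solutions, asymptotic to a nearly flat wedge, which form a corner. Formal asymptotics there attribute the singularity to short capillary waves arriving from infinity. Short gravity waves are slow, so that mechanism is not available for \eqref{euler}. We answer the question as follows.

\begin{thm}[Informal]\label{thm:intro}
Let $g\ge0$. There is a solution of \eqref{euler} on a finite interval $[0,T)$ which is real analytic, has finite energy and lies in every Sobolev space, and for which the curvature and $\nabla u$ become unbounded as $t\to T$. The interface is uniformly chord arc on $[0,T)$, and at time $T$ it has a corner of angle close to $2\pi/3$.
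\end{thm}

The precise statement is Theorem \ref{thm:main}. We make some comments.

\begin{enumerate}
\item The problem has no forcing, vorticity or solid boundary, and the data have no corner. For $g>0$ the solution is the one given by \cite{Wu97}, and $T$ is its maximal time of existence. So the second alternative in the blow up criterion of \cite{Ag23} occurs for smooth data.
\item The rates are $\|\nabla u\|_\infty\approx(T-t)^{-1}$ and $\|\kappa\|_\infty\approx(T-t)^{-\Rea\beta}$, where $\kappa$ is the curvature and $\beta$ is close to $2$.
\item By scaling, the energy can be made as small as we like. The slope is not small.
\item The exponent $\beta$ is allowed to be complex, and we do not know whether $\Ima\beta=0$. If it is not, the two sides of the corner are logarithmic spirals which wind very slowly. For this reason we do not claim that the interface is a graph.
\item The stability that we prove has finite codimension, and we make no claim about generic data. We do not treat periodic waves or bounded drops.
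\end{enumerate}

\medskip\noindent\textbf{Heuristics and main ideas.}
The Stokes corner flow is steady, and it is also invariant under the scaling $z\sim t^2$. It is therefore a self-similar solution with exponent $\beta=2$. We perturb it to a smooth one, and there are two obstacles.

The first is the corner. We round it off at a small scale $\ell$, using the inner solution of Longuet-Higgins and Fox \cite{LF77,Mc97}. Far from the crest, this solution differs from the corner flow by a term which oscillates in $\log\ell$.

The second is that in similarity variables the surface flow has a stagnation point on one face of the corner. The profile equation degenerates there, and its solutions typically have an oscillatory singularity. We work with functions which are holomorphic near this point. This imposes finitely many conditions, which we meet by varying the behavior at infinity and the complex exponent $\beta$. The key fact is Proposition \ref{prop:outer}: at most one real condition remains, and the tail of the rounded crest enters it nontrivially. As that tail oscillates, the condition holds for a sequence $\ell\to0$. Proposition \ref{prop:outer} needs no numerical input. It follows from a conserved flux at real frequencies, together with analytic continuation in the frequency.

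The profile has infinite energy. However, as the singular time approaches, the rescaled surface flow points away from the stagnation point, so the rescaled evolution enlarges domains of analyticity. Its linearization is then a compact perturbation of a decaying flow, and the stable manifold of the profile contains data of finite energy.

The general scheme of gluing a steady state with an oscillating tail into a singular solution, and then truncating the profile, is known from supercritical heat equations; see Collot, Rapha\"el and Szeftel \cite{CRS19}. Compactness through a gain of analyticity is familiar from renormalization \cite{La82}.

Section \ref{sec:not} introduces the equations and Section \ref{sec:res} states the results. Sections \ref{sec:inner} and \ref{sec:outer} study the rounded crest and the corner flow. We glue them in Section \ref{sec:glue} and prove blow up in Section \ref{sec:blow}. Section \ref{sec:app} collects standard tools.

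\section{Notation, preliminaries and equations of motion}\label{sec:not}

\subsection{Notation}
Let $P_-$ be the lower half plane and $\jp w=(1+|w|^2)^{1/2}$. A \emph{cone} is a set $\{\Ima w<\rho\jp w\}$ with $\rho>0$ small. A function on $\R$ is \emph{holomorphic} if it is the boundary value of a holomorphic function on $P_-$ of polynomial growth. When an identity on $\R$ is continued off the real line, $\bar h$ stands for $\overline{h(\bar w)}$, and $\Rea h$, $\Ima h$, $|h|^2$ are read accordingly. This convention does not apply inside estimates. We put
\[
\Pp_Hh(w)=\frac1{2\pi i}\int_\R\frac{h(w')}{w-w'}\,dw'\quad(w\in P_-),\qquad \Pp_A=1-\Pp_H,\qquad \Pp_\ell h=(w-i\ell)\,\Pp_H\frac h{w-i\ell}.
\]
For $\ell>0$, the operator $\Pp_\ell$ projects functions of growth $|w|^\gamma$, $\gamma<1$, onto the holomorphic ones. The function $(1-\Pp_\ell)h$ is antiholomorphic, and $(\Pp_\ell h)'=\Pp_Hh'$.

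For $\ell\ge0$ let $\vr=|w|+\ell$. Given a set $\Gamma\supset\R$ and a weight $m$, we let $\|h\|_{k,m}$ be the supremum over $w_0\in\Gamma$ of $m(w_0)^{-1}$ times the $C^{k,1/2}$ norm of $h$ on $\Gamma\cap\{|w-w_0|<\vr(w_0)/2\}$. The H\"older norm is computed after rescaling the disc to unit size.

\subsection{The system of equations on the boundary}
Let $Z(\cdot,t):P_-\to\Omega(t)$ be conformal, $R=1/Z'$ and $V=\bar u\circ Z$. As long as $Z$ is univalent, \eqref{euler} is equivalent to the following system for holomorphic $R,V$ \cite{Wu97,Ag23}:
\begin{equation}\label{sys}
\begin{aligned}
R_t+bR'&=(b'-R\bar V')R,& b&=2\Rea\Pp_A(\bar VR),\\
V_t+bV'&=ig-iAR,& A&=g+2\Rea\Pp_A(i\bar VV').
\end{aligned}
\end{equation}
The map $Z$ is recovered from $Z_t+bZ'=\bar V$. Adding a real function of $t$ to $b$ only translates the parameter $w$. We have Wu's formula
\begin{equation}\label{Apos}
A(w)=g+\frac1{2\pi}\int_\R\Big|\frac{V(w)-V(w')}{w-w'}\Big|^2dw'.
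\end{equation}
The functions $U=b-\bar VR$ and $\Pi=A-i\bar VV'=g-i\Pp_H(|V|^2)'$ are holomorphic, and \eqref{sys} can be written as
\begin{equation}\label{hol}
R_t=U'R-UR',\qquad V_t=ig-UV'-i\Pi R.
\end{equation}

\subsection{Steady and self-similar solutions}
Fix $G=2\sqrt3$, and let $F$ be the complex potential, so that $V=F'/Z'$. Consider zero gravity and a frame with acceleration $iGt^{\beta-2}$, where $\beta\in\C$. The ansatz $t^\beta Z(w/t^\nu)$, $t^{2\Rea\beta-1}F(w/t^\nu)$ turns the Bernoulli and kinematic conditions into
\begin{equation}\label{prof}
\begin{aligned}
\mathcal B&:=\tfrac12|V|^2+G\Ima Z+\Rea\big((2\Rea\beta-1)F-\beta VZ\big)=0,\\
\mathcal K&:=\Ima F'+\Ima(\beta Z\bar Z')=0 .
\end{aligned}
\end{equation}
The terms which do not contain $\beta$ form the steady equations with gravity $G$.

Consider a steady solution with $F=w$, and put $q=|V|$. The function $A=i\bar VV'+GZ'$ is real, by the derivative of the Bernoulli condition. We write perturbations as $\delta Z=Z'\xi$ and $\delta F=f+\xi$, with $\bu=(f,\xi)$ holomorphic. Then $\delta V=Vf'+V'\xi$, and the linearization of $(\frac12|V|^2+G\Ima Z,\ q^2\Ima F')$ is
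\begin{equation}\label{S}
S\bu=\big(q^2\Rea f'+A\Ima\xi,\ q^2\Ima(f+\xi)'\big).
\end{equation}
We also put $I\bu=(\varphi,\chi)=(\Rea f,\Ima\xi)$. Note that $\Ima f'=-|D|\varphi$ and $\Rea\xi'=|D|\chi$.

Let $r=(iw)^{1/3}$, which ranges over the sector $|\arg r|<\pi/6$. On $\R$ let $\tau=w^{1/3}$ be the real cube root. Put $\sD=3w\partial_w=r\partial_r=\tau\partial_\tau$ and $\sN=3|w||D|$. The operator $\sN$ multiplies $|\tau|^\lambda$ by $-\lambda\tan\frac{\pi\lambda}6$ and $\sgn\tau\,|\tau|^\lambda$ by $\lambda\cot\frac{\pi\lambda}6$. The \emph{Stokes corner} is
\[
Z_0=-\tfrac{i\sqrt3}2r^2,\qquad F_0=w,\qquad V_0=\sqrt3\,r,\qquad q^2=3\tau^2,\qquad A=\sqrt3/|\tau| .
\]
It solves the steady equations, and it solves \eqref{prof} with $\beta=2$ because $Z_0/Z_0'=3w/2$. For it,
\begin{equation}\label{S0}
S_0\bu=\Big(\varphi_\tau+\frac{\sqrt3}{|\tau|}\chi,\ \chi_\tau-\frac1{|\tau|}\sN\varphi\Big).
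\end{equation}
An \emph{exponent} of a dilation invariant problem is a number $\lambda$ for which there is a solution homogeneous of degree $\lambda$ in $r$. Let $\mu>0$ solve $\mu\tanh\frac{\pi\mu}6=\sqrt3$, and define the space of oscillating modes
\[
\cE=\{(-e,e):\ e=i(cr^{i\mu}+\bar cr^{-i\mu}),\ c\in\C\}.
\]

\begin{lem}\label{lem:exp}
\begin{enumerate}
\item In $|\Rea\lambda|\le5$, the Robin problem $\sN\chi=\sqrt3\chi$ has only the exponents $\pm i\mu$ (with $\chi$ even) and $\pm1$ (with $\chi$ odd). They are simple.
\item The solutions of $S_0\bu=0$ which are finite sums of terms $r^\lambda\log^kr$ with $0\le\Rea\lambda<4$ are spanned over $\R$ by $\cE$ and
\[
(1,0),\quad(i,0),\quad(0,1),\quad(\log r,-\tfrac{2\sqrt3}\pi\log r),\quad(-V_0,V_0),\quad(0,w).
\]
\end{enumerate}
\end{lem}
\begin{proof}
In (1), $\lambda^2$ is an eigenvalue of $-y''$ on $(-\frac\pi6,\frac\pi6)$ with $\partial_ny=\sqrt3y$. Hence $\lambda^2$ is real, and we solve $-\lambda\tan\frac{\pi\lambda}6=\sqrt3$ and $\lambda\cot\frac{\pi\lambda}6=\sqrt3$. In (2), the condition $\Ima(f+\xi)'=0$ on both rays makes $f+\xi$ a real combination of $1,i,\log r,w$. After subtracting listed solutions we have $f=-\xi$. Then $\Ima\xi$ solves the Robin problem, and (1) applies.
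\end{proof}

\section{Main results}\label{sec:res}

\begin{thm}\label{thm:main}
Let $g\ge0$ and $\ep>0$. There exist $T>0$, $\beta\in\C$ and $\nu\in\R$ with $|\beta-2|+|\nu-3|<\ep$, and a solution of \eqref{sys} on $[0,T)$, with the following properties.
\begin{enumerate}
\item On every compact subinterval of $[0,T)$, the functions $R-1$ and $V$ are holomorphic and uniformly $O(\jp w^{-3/2})$ in a cone. The functions $Z-w$, $Z'-1$, $R-1$ and $V$ belong to $C([0,T),H^k(\R))$ for all $k$, and the energy is finite.
\item For all $t<T$ the map $Z(\cdot,t)$ is univalent, and for all real $w_1<w_2$
\[
\int_{w_1}^{w_2}|Z'(w,t)|\,dw\le3\,|Z(w_2,t)-Z(w_1,t)|.
\]
\item As $t\to T$ we have $\|\nabla u(t)\|_\infty\approx(T-t)^{-1}$ and $\|\kappa(t)\|_\infty\approx(T-t)^{-\Rea\beta}$.
\item Let $t'=1-t/T$ and $p=\beta/\nu$. After a time dependent translation of $w$, the functions $t'^{\,\beta-\nu}R(t'^{\,\nu}y,t)$ converge locally uniformly to a nonzero multiple of a profile $R_*(y)$ from Theorem \ref{thm:prof}. For real $w\ne0$ the limit $Z'(w,T)$ exists, and $Z'(w,T)=c(iw)^{p-1}(1+o(1))$ as $w\to0$, with $c\neq0$.
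\end{enumerate}
\end{thm}

Thus the final interface is asymptotic to the boundary of the region $\{(iw)^p:w\in P_-\}$, up to a similarity. This is a corner of opening $\pi|p|^2/\Rea p$, and it is straight if $p$ is real.

In the next theorem $Z_\ell(w)=\ell^{2/3}Z_1(w/\ell)$ is the rounded crest of Section \ref{sec:inner}. As $V_*$ grows at infinity, $b$ is defined with $1-\Pp_1$ in place of $\Pp_A$, up to a real function of time.

\begin{thm}\label{thm:prof}
For every small $\ep>0$ there exist $\beta\in\C$, $\nu\in\R$ and $\ell>0$ with $|\beta-2|+|\nu-3|+\ell<\ep$, and functions $R_*,V_*$ which are holomorphic and $O(\jp y^{0.35})$ in a cone, such that
\[
R=t^{\nu-\beta}R_*(w/t^\nu),\qquad V=t^{\bar\beta-1}V_*(w/t^\nu),\qquad b=t^{\nu-1}b_*(w/t^\nu)
\]
solve \eqref{sys} with $g=0$ for $t>0$. Moreover, with $p=\beta/\nu$:
\begin{enumerate}
\item On $\overline{P_-}$ we have $1/R_*=(1+iy)^{p-2/3}Z_\ell'(y)(1+O(\ep))$ with a universal implied constant, and $R_*=c_*(iy)^{1-p}(1+o(1))$ at infinity, with $c_*\ne0$.
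\item The function $B=\nu y-b_*$ has exactly one real zero $y_0$, and $B'(y_0)>0$.
\end{enumerate}
\end{thm}

\section{The rounded crest}\label{sec:inner}

We use two results on Nekrasov's equation, which we write in the rescaled form
\begin{equation}\label{nek}
\theta(x)=\frac1{3\pi}\int_0^{n\pi}\log\Big|\frac{\sin\frac{x+s}{2n}}{\sin\frac{x-s}{2n}}\Big|\frac{\sin\theta(s)}{N(s)}\,ds,\qquad N(s)=1+\int_0^s\sin\theta .
\end{equation}
For $n=\infty$ the kernel is $\log|\frac{x+s}{x-s}|$.
\begin{itemize}
\item For every finite $n>3$ there is a continuous solution with $0<\theta\le\pi/3$ on $(0,n\pi)$. Existence is due to Keady and Norbury \cite{KN78}, and Amick \cite{Am87} gives a better bound. See also \cite{To96}.
\item If $n=\infty$ and $N$ is replaced by $\int_0^s\sin\theta$, the only solution with $\inf\theta>0$ and $\sup\theta\le\pi/3$ is $\theta=\pi/6$. This is due to Amick, Fraenkel and Toland \cite{AFT82}.
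\end{itemize}
The solution below was introduced in \cite{LF77} and studied rigorously by McLeod \cite{Mc97}. We need its nondegeneracy and the fact that its oscillating tail does not vanish.

\begin{prop}\label{prop:inner}
There is a steady solution $Z_1$ with $F=w$, holomorphic in a cone, such that $|Z_1'|\approx\jp w^{-1/3}$ in the cone and $|\arg Z_1'|\le\pi/3$ in $\overline{P_-}$. Moreover:
\begin{enumerate}
\item The function $\xi_1=\frac23Z_1/Z_1'-w$ is bounded in the cone, and $Z_1'=Z_0'(1+O(1/w))$ at infinity. On $\R$ we have $(-\xi_1,\xi_1)=\be_1+o(1)$ at infinity, with $0\ne\be_1\in\cE$.
\item The operator $S_1$ given by \eqref{S} has a right inverse which is bounded from the norm $\|\cdot\|_{0,\jp w^{-1/6}}$ to the norm $\|\cdot\|_{1,\jp w^{1/6}}$. Here $\Gamma=\R$ and $\ell=1$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: existence.} Take a solution of \eqref{nek}, and let $x\le n$. The kernel is bounded below on $[x/2,x]^2$. Integrating \eqref{nek} over $[x/2,x]$ therefore gives
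\[
\int_{x/2}^x\theta\gtrsim\frac x{N(x)}\int_{x/2}^x\theta .
\]
Hence $N(x)\approx1+x$, uniformly in $n$. For $x\le n$ the kernel is at most $\log|\frac{x+s}{x-s}|$. By equicontinuity and dominated convergence we obtain a solution for $n=\infty$, with $0<\theta\le\pi/3$ and $N\approx1+x$.

Extend $\theta$ oddly and $N$ evenly, and put $q^3=3GN$. Equation \eqref{nek} says that $\log q+i\theta$ is holomorphic. Let $1/Z_1'=V=qe^{i\theta}$. Then
\begin{equation}\label{q3}
(q^3)'=3G\sin\theta,
\end{equation}
which is the derivative of the Bernoulli condition. We fix the constant in $Z_1$ by this condition and by $\Rea Z_1(0)=0$. Bootstrapping on each disc of radius $\jp w/2$ gives $|\partial^k\log V|\lesssim\jp w^{-k}$ for $k\ge1$. Since $Z_1'=[iG(Z_1-\bar Z_1)\bar Z_1']^{-1}$ on $\R$, Lemma \ref{lem:refl} extends $Z_1$ to a cone.

As $GZ_1'$ is holomorphic and decays, we have $A=2\Rea\Pp_A(i\bar VV')$, which is positive by \eqref{Apos}. Also $q^2V'=iG-iAV$, so that
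\begin{equation}\label{mono}
(q\cos\theta)'=Aq^{-1}\sin\theta>0\qquad\text{for }w>0.
\end{equation}

\textbf{Step 2: behavior at infinity.} For large $C$ and $x\ge1$, equation \eqref{nek} gives $\theta(x)\gtrsim\log(N(Cx)/N(x))\gtrsim1$. By the theorem of \cite{AFT82}, every limit of $\theta(\lambda\,\cdot)$ as $\lambda\to\infty$ equals $\pi/6$. Hence $Z_1/Z_0\to1$ with all scale invariant derivatives. In particular $\xi_1=o(|w|)$ and $|w|A/q^2\to1/\sqrt3$.

Let $J=|D|-A/q^2$. Then $S_1(-\xi,\xi)=(-q^2J\Ima\xi,0)$. All the $Z_\ell$ are steady solutions and $\partial_\ell Z_\ell|_{\ell=1}=Z_1'\xi_1$. So the even function $\chi_1=\Ima\xi_1$ solves $J\chi_1=0$.

By Lemma \ref{lem:exp} there is no exponent with $\frac12\le\Rea\lambda\le4$ in the even class. Proposition \ref{prop:kon} gives $\xi_1=O(\jp w^{1/6})$. This implies $Z_1/Z_0=1+O(|w|^{-5/6})$, so the coefficient of $J$ converges at a power rate. A second application of Proposition \ref{prop:kon} gives
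\[
(-\xi_1,\xi_1)=\be_1+O(|w|^{-1/6}),\qquad\be_1\in\cE .
\]
No real constant appears because $\Rea\xi_1$ is odd. The equation $\xi_1'+\bar\xi_1'=-iAq^{-2}(\xi_1-\bar\xi_1)$ and Gronwall's inequality bound $\xi_1$ in a smaller cone. This gives (1), except for $\be_1\neq0$.

\textbf{Step 3: the kernel of $J$.} Let $J\chi=0$ with $\chi=O(\jp w^{1/6})$. Let $\xi=O(\jp w^{1/6})$ be holomorphic with $\Ima\xi=\chi$, and put
\[
h=\delta V/V=-(Z_1'\xi)'/Z_1'=O(\jp w^{-5/6}).
\]
For $\xi=\xi_1$ we get $h(0)=1/3$. For $\xi=1$ we get $h(0)=i\theta'(0)$, and $\theta'(0)>0$ by \eqref{nek}. After subtracting a real combination of these two we may assume that $h(0)=0$. Cauchy's theorem then gives $\int_\R h^2\,dw/w=0$.

The linearization of \eqref{q3} reads $\eta'=G\cos\theta\,\Ima h$, where $\eta=q^3\Rea h$. Let $k=wq^3\cos\theta$. By \eqref{mono} and the symmetry, $k'>0$ on $\R$. Taking the imaginary part of the integral above and integrating by parts,
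\[
0=\int_\R\frac{\eta\eta'}k\,dw=\frac12\int_\R\frac{k'\eta^2}{k^2}\,dw .
\]
So $h=0$, and $Z_1'\xi$ is a constant which tends to $0$ at infinity. Thus the kernel of $J$ in the weight $\jp w^{1/6}$ is spanned by $\chi_1$.

\textbf{Step 4: conclusion.} By Proposition \ref{prop:kon}, $J$ is Fredholm in the weights $\jp w^{\pm1/6}$, and its range in each is the annihilator of its kernel in the other.

Suppose that $\be_1=0$, so that $\chi_1$ lies in the decaying space. Let $\chi$ be smooth and equal near infinity to a nonzero solution of the Robin problem with exponents $\pm i\mu$. Then $J\chi=O(\jp w^{-7/6})$, and $J\chi$ is orthogonal to $\chi_1$. Hence $J\chi=J\psi$ with $\psi$ decaying. Now $\chi-\psi$ lies in the kernel and does not decay, which contradicts Step 3.

Therefore $\be_1\neq0$. The kernel of $J$ in the decaying space is trivial, and $J$ is onto in the weight $\jp w^{1/6}$. To solve $S_1\bu=(h_1,h_2)$, first find $f+\xi$ from $\Ima(f+\xi)=\int_0^wh_2/q^2$. Then solve $J\chi=\Rea(f+\xi)'-h_1/q^2$.
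\end{proof}

\section{The linearization at the Stokes corner}\label{sec:outer}

\subsection{The spaces and the main proposition}
The stagnation point of the corner flow in similarity variables is $w=1$. Let
\[
D=\{|\Rea\log w|+2|\Ima\log w|<\delta_0\},\qquad\Gamma=\R\cup\overline D,
\]
with $\delta_0$ so small that $Z_\ell$ is holomorphic near $\overline D$ for all $0<\ell\le1$. For $0\le\ell\le1$ we define three spaces.
\begin{itemize}
\item $X_\ell'$ consists of the pairs $(f,\xi)$ which are holomorphic in $P_-\cup D$, continuous up to the boundary and $O(|w|^{5/6})$ at infinity. Its norm is $\|\cdot\|_{1,\vr^{1/6}+\vr^{5/6}}$.
\item $Y_\ell$ consists of the pairs which are real on $\R$ and holomorphic in $D$. Its norm is $\|\cdot\|_{0,\vr^{-1/6}+\vr^{5/6}}$.
\item $X_\ell$ is the product of $X_\ell'$ with the space of parameters $(c_1,c_2,a_1,a_2)\in\C^3\times\R$.
\end{itemize}
Let $E=1+iw$. To $x\in X_\ell$ we associate
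\begin{equation}\label{ansatz}
\begin{gathered}
Z=e^{c_1}E^{a_1}(Z_\ell+Z_\ell'\xi),\qquad F=e^{c_2}E^{a_2}(w+f+\xi),\\
p=\tfrac23+a_1,\qquad\nu^{-1}=2\Rea p-1-a_2,\qquad\beta=\nu p .
\end{gathered}
\end{equation}
Then $2\Rea\beta-1=\nu(1+a_2)$. With $q_\ell=1/|Z_\ell'|$ and $\mathcal B,\mathcal K$ as in \eqref{prof}, put
\[
\cF_\ell(x)=\big(|E|^{-a_2}\mathcal B,\ |E|^{-2\Rea a_1}q_\ell^2\mathcal K\big).
\]

\begin{lem}\label{lem:nonlin}
Let $\ell>0$. On the ball $\|x\|\le c\ell^{5/6}$ the map $\cF_\ell:X_\ell\to Y_\ell$ is smooth and satisfies $\|D^2\cF_\ell\|\lesssim\ell^{-5/6}$. Moreover
\begin{equation}\label{F0}
\cF_\ell(0)=3\ell\,I(-\xi_1,\xi_1)(w/\ell),\qquad\|\cF_\ell(0)\|\lesssim\ell .
\end{equation}
\end{lem}
\begin{proof}
Formula \eqref{F0} follows from $Z_\ell/Z_\ell'=\frac32(w+\ell\xi_1(w/\ell))$.

Near a point with $|w|\le2$, a perturbation with $\|x\|\le c\vr^{5/6}$ changes $Z$, $Z'$ and $F'$ by relative amounts $O(c)$. So $\cF_\ell$ is there an analytic function of $x$ of size $O(\vr^{2/3})$. By Cauchy's estimate its second derivative is $O(\vr^{-1})=O(\ell^{-5/6}\vr^{-1/6})$.

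For $|w|\ge1$ and $x$ in a fixed small ball, we have
\[
pZ/Z'-w=O(|w|^{5/6}),\qquad E^{-a_2}\big((1+a_2)F-wF'\big)=O(|w|^{5/6}),
\]
analytically in $x$. The terms of \eqref{prof} which contain $\beta$ are
\[
\nu\Rea\big((1+a_2)F-F'\,pZ/Z'\big)\quad\text{and}\quad\nu|Z'|^2\Ima(pZ/Z'-w).
\]
Hence they contribute $O(|w|^{5/6})$ to $\cF_\ell$. The other terms contribute $O(|w|^{2/3+C\|x\|})$.
\end{proof}

Let $L_\ell=D\cF_\ell(0)$. For $\ell=0$ the same formal linearization defines a bounded operator $L_0:X_0\to Y_0$. On $X_\ell'$ we have $L_\ell=S_\ell+T_\ell$, where $T_\ell$ is a first order operator of size $|\bu|+\vr|\bu'|$. Using $Z_0=\frac32wZ_0'$ we find
\[
T_0=(3-\sD)I .
\]
At $\ell=0$, a variation of the parameters corresponds to the pair with
\begin{equation}\label{param}
\xi=\tfrac32w(c_1+a_1\log E),\qquad f+\xi=w(c_2+a_2\log E).
\end{equation}
On it, $L_0$ equals $S_0+T_0$ plus the effect of varying $\beta$. The latter is a real combination of $(w,0)$ and $(0,w)$.

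\begin{prop}\label{prop:outer}
The range of $L_0$ is closed, $\Ran L_0+I\cE=Y_0$, and $\Ran L_0\cap I\cE\ne\{0\}$.
\end{prop}

\subsection{Exponentially decaying modes}
The time dependent linearized equation is $\partial_tI\bu+S_0\bu=0$. We will build self-similar solutions out of the modes $e^{-\sigma t}$, and by scaling it suffices to study $\sigma=1$. Call $\bu$ \emph{admissible} if it is holomorphic and bounded, its derivatives grow at most polynomially at infinity, and near $0$ it equals a constant, plus an element of $\cE$, plus $O(|r|^{1/2})$.

\begin{lem}\label{lem:modes}
Let $k$ be smooth and vanish to infinite order at $0$ and $\infty$. Then $(S_0-I)\bu=(0,k)$ has an admissible solution. For $k=0$ there is an admissible solution whose part in $\cE$ is not zero.
\end{lem}

\begin{proof}
Let $M_\pm=(\sD\mp\tau)^2+\sqrt3\,\sN$. By \eqref{S0} the equation is equivalent to
\[
\chi=-\tfrac1{\sqrt3}\sgn\tau\,(\sD-\tau)\varphi,\qquad M_+\varphi=-\sqrt3|\tau|k .
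\]
The operators $M_+$ and $M_-$ are transposes for the measure $d\tau/|\tau|$, and $\tau\mapsto-\tau$ exchanges them.

\textbf{Step 1: Fredholm theory.} For $\gamma=\pm\frac12$ let $H_\gamma=|\tau|^\gamma L^2(d\tau/|\tau|)$, and let $H^2_\gamma$ consist of those $\varphi$ with $\jp\tau^{2-j}\sD^j\varphi\in H_\gamma$ for $j\le2$.

Near $0$ the model operator is $\sD^2+\sqrt3\sN$. In $|\Rea\lambda|\le\frac12$ it has a double exponent $0$, with even solutions, and simple exponents $\pm i\mu$, with odd solutions. So it is invertible in both weights. On $|\tau|\ge\tau_0\gg1$ we invert $\sD\mp\tau$ by integrating against an exponential in the direction in which it decays. This gains a factor $\tau$ or a derivative $\sD$, so $\sN$ is a perturbation of relative size $1/\tau_0$. Patching these inverses gives a two sided parametrix. Consequently $M_\pm:H^2_\gamma\to H_\gamma$ is Fredholm, its range is the annihilator of the kernel of $M_\mp$ in $H_{-\gamma}$, and that kernel lies in $H^2_{-\gamma}$.

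By Proposition \ref{prop:kon}, an element of the kernel in $H_{-1/2}$ has near $0$ the form
\[
a+a'\log|\tau|+\sgn\tau\,(c_+|\tau|^{i\mu}+c_-|\tau|^{-i\mu})+O(|\tau|^{1/2}).
\]
The boundary term in Green's formula depends only on these coefficients. It pairs $a$ with $a'$, and it is nondegenerate on the coefficients $c=(c_+,c_-)$.

Let $\cN_\pm$ be the space of real elements of the kernel of $M_\pm$ with $a'=0$, and let $\zeta$ be a cutoff equal to $1$ near $0$. The range of $M_+$ on $H^2_{1/2}\oplus\R\zeta$ is then the annihilator of $\cN_-$. Suppose that $c=0$ on all of $\cN_+$, and hence by reflection on $\cN_-$. Then this range contains $M_+(\zeta e)$ for every oscillating mode $e$. Subtracting, we get an element of $\cN_+$ with $c\ne0$, a contradiction. So \emph{some $\varphi_*\in\cN_+$ has $c\ne0$.}

If we add the modes $\zeta e$ to the domain, the range becomes the annihilator of $\{\varphi\in\cN_-:c=0\}$. A solution in this domain gives an admissible pair, by elliptic regularity. It therefore remains to prove that
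\[
\cN^0:=\{\varphi\in\cN_+\otimes\C:\ c=0\}=\{0\}.
\]

\textbf{Step 2: analytic continuation.} Let $\varphi\in\cN_+\otimes\C$ and $\omega=e^{i\pi/6}$. Splitting $\varphi$ into its holomorphic and antiholomorphic parts, we write
\[
\varphi(\pm\rho)=f_1(\omega^{\pm1}\rho)+f_2(\omega^{\mp1}\rho),\qquad\rho>0,
\]
with $f_1,f_2$ holomorphic in $|\arg r|<\pi/6$. By elliptic regularity, they and their first three $r$ derivatives are $O(1/|r|)$ at infinity in the closed sector. Let
\[
K_\pm=(\sD\pm\rho)^2+i\sqrt3\sD,\qquad\tilde K_\pm=(\sD\pm\rho)^2-i\sqrt3\sD .
\]
On the two rays, the equation $M_+\varphi=0$ reads
\begin{equation}\label{odes}
K_-[f_1(\omega\rho)]=-\tilde K_-[f_2(\bar\omega\rho)],\qquad K_+[f_2(\omega\rho)]=-\tilde K_+[f_1(\bar\omega\rho)].
\end{equation}
The right sides involve arguments which are smaller by $\pi/3$ than those on the left. Solving these linear ODEs repeatedly continues $f_1,f_2$ to all $\arg r\ge-\pi/6$ on the Riemann surface of the logarithm.

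Near $0$ the ODEs have bounded coefficients in the variable $\log\rho$. Integrating along arcs, we see that the expansion of $f_j$ in $1$ and $r^{\pm i\mu}$, with remainder $O(|r|^{1/2})$, persists in every sector.

Near infinity, $\rho^{-2}K_\pm=(\partial_\rho\pm1)^2+O(1/\rho)$, where the error is a first order operator. Suppose that the right side in \eqref{odes} is $O(|\rho|)$ in a narrow sector. Then variation of constants gives a particular solution which is $O(1/|\rho|)$ there. We integrate from infinity along a direction of the sector in which $e^{\mp\rho}$ grows, and outwards if $e^{\mp\rho}$ decays in the whole sector. The homogeneous solutions are $e^{\mp\rho}$ times Bessel type functions of size $e^{O(\sqrt{|\rho|})}$.

Hence the bound $O(1/|\rho|)$ propagates counterclockwise, except across a ray where $e^{\mp\rho}$ turns from small to large. The first such ray is $\arg\rho=\pi/2$ for $K_+$, and $\arg\rho=3\pi/2$ for $K_-$. Near the former,
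\begin{equation}\label{stokes}
f_2(\omega\rho)=e^{-\rho}Y(\rho)+O(1/|\rho|),\qquad K_+[e^{-\rho}Y]=0 .
\end{equation}
Here $Y$ is unique and depends linearly on $\varphi$. If $Y=0$, then $f_1(\omega\rho)$ and $f_2(\omega\rho)$ are $O(1/|\rho|)$ for $0\le\arg\rho<3\pi/2$.

On the ray $\rho=ix$ write $Y=x^{-i\sqrt3/2}y(x)$. Then
\[
\sD^2y+(\tfrac34+\sqrt3\,x)y=0 .
\]
This is a real Bessel equation, and $y=O(x^{-1/4})$, $\sD y=O(x^{1/4})$. The constant $\mathcal W(Y)=\Ima(\bar y\,\sD y)$ is a Hermitian form of signature $(1,1)$ on its two dimensional space of solutions.

\textbf{Step 3: the flux.} For $|\vartheta|\le\pi/6$ put $\Phi(x,\vartheta)=f_1(ixe^{i\vartheta})+f_2(ixe^{-i\vartheta})$. This function is harmonic in $(\log x,\vartheta)$. By \eqref{odes}, its traces $\Phi_\pm$ on $\vartheta=\pm\pi/6$ satisfy
\[
(\sD\mp ix)^2\Phi_\pm\pm\sqrt3\,\partial_\vartheta\Phi=0 .
\]
Differentiating, we check that
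\[
\mathcal J=\sum_\pm\Ima\big(\bar\Phi_\pm(\sD\mp ix)\Phi_\pm\big)-\sqrt3\,\Ima\int_{-\pi/6}^{\pi/6}\bar\Phi\,\sD\Phi\,d\vartheta
\]
does not depend on $x$.

Let $x\to\infty$. The wave in \eqref{stokes} decays exponentially outside an angle $1/x$ of the ray $\vartheta=-\pi/6$, so the integral is $O(x^{-1/2})$. In the sum, every term which contains an $O(1/x)$ part tends to zero. Hence $\mathcal J=\mathcal W(Y)$.

Now let $x\to0$. The rotation by $i$ multiplies $c_\pm$ by $e^{\mp\pi\mu/2}$, and the oscillating part of $\Phi$ has the angular profile $s(\vartheta)=\sinh\mu\vartheta/\sinh\frac{\pi\mu}6$. The constant $a$ does not contribute, by parity. We obtain
\begin{equation}\label{flux}
\mathcal W(Y)=\mu\Big(2-\sqrt3\int_{-\pi/6}^{\pi/6}s^2\,d\vartheta\Big)\big(e^{-\pi\mu}|c_+|^2-e^{\pi\mu}|c_-|^2\big).
\end{equation}
The first bracket is at least $2-\pi/\sqrt3>0$.

The solution $\varphi_*$ is real, so it has $|c_+|=|c_-|\ne0$. Therefore $\mathcal W(Y_*)\ne0$. If $\varphi\in\cN^0$, then \eqref{flux} gives $\mathcal W(Y_*+zY)=\mathcal W(Y_*)$ for all $z\in\C$. So $Y$ is a null vector orthogonal to $Y_*$. In signature $(1,1)$ this forces $Y=0$.

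\textbf{Step 4: monodromy.} Let $\varphi\in\cN^0$. By Steps 2 and 3, the pair $(f_2(e^{i\pi}r),f_1(e^{i\pi}r))$ is $O(1/|r|)$ at infinity in $|\arg r|\le\pi/6$. Near $0$ it is a constant plus $O(|r|^{1/2})$. It solves \eqref{odes}, because $\rho\mapsto-\rho$ exchanges the two equations. So it defines an element of $\cN^0$, and we have an injective linear map of this finite dimensional space to itself.

If $\cN^0\ne\{0\}$, take an eigenvector. Then $f_j(e^{2\pi i}r)=e^{2\pi i\lambda}f_j(r)$ for some $\lambda\in\C$. The function $r^{-\lambda}f_j$ is single valued on $\C\setminus\{0\}$ and polynomially bounded at both ends, so it is a Laurent polynomial. But $f_j$ is bounded at $0$ and decays at infinity. Hence $f_1=f_2=0$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop:outer}}
\textbf{Step 1: closed range.} On $X_0'$ we have
\[
L_0\bu=\Big((1-\tau)\varphi_\tau+3\varphi+\frac{\sqrt3}{|\tau|}\chi,\ (1-\tau)\chi_\tau+3\chi+\Ima f_\tau\Big).
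\]
Near $0$ this is $S_0$ up to a relative error $O(|\tau|)$, and $S_0$ has no exponent with $\Rea\lambda=\frac12$. Near infinity it is $(3-\sD)I$ up to a relative error $O(1/|\tau|)$, and the weight $|\tau|^{5/2}$ avoids the exponent $3$. Proposition \ref{prop:kon} gives estimates at both ends.

On the compact part of $\Gamma$, the first component controls $\varphi_\tau$ in $C^{1/2}$ up to lower order terms. This includes $\overline D$, since division by $1-\tau$ is bounded on holomorphic functions which vanish at the interior point $1$. Privalov's theorem then controls $f'$ on the lower side. The identity $f=2\varphi-\bar f$ controls it on the upper half of $D$. The second component now controls $\chi_\tau$, and hence $\xi'$, in the same way.

Thus $\|x\|\lesssim\|L_0x\|$ up to a compact seminorm, and $\Ran L_0$ is closed. So is $\Ran L_0+I\cE$. The latter space is also closed under bounded pointwise limits, since we can choose bounded preimages and apply the Arzel\`a--Ascoli theorem.

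\textbf{Step 2: superposition.} Let $\bu$ be an admissible solution of $(S_0-I)\bu=(0,k)$. We first remove the motion of the crest. For $z\in\C$ let
\[
\mathbf t=(G\Ima z-\bar zZ_0-zV_0,\ zV_0),\qquad\mathbf j=(\Rea(\bar zZ_0),0).
\]
The pair $\mathbf t$ describes a translation of the frame by $ze^{-t}$. Using $q^2V_0'=iG-iAV_0$ and $q^2Z_0'=\bar V_0$, we check that $(S_0-I)\mathbf t=\mathbf j$. The constants $(i,0)$ and $(0,1)$ are annihilated by $S_0-I$.

Expand $\bu$ at $0$ by Proposition \ref{prop:kon} and Lemma \ref{lem:exp}(2). Subtracting the two constants and choosing $\Ima z$, we remove the term of degree $0$. The term of degree $1$ is then a multiple of $(-V_0,V_0)$, and we remove it by choosing $\Rea z$. There is then no term of degree $2$. The source $\mathbf j$ has degree $2$, and it equals $S_0(-cw,cw)$ for a suitable $c\in\C$. Hence the resulting function $\tilde\bu=\bu-\mathbf t-\text{const}$ solves $(S_0-I)\tilde\bu=(0,k)-\mathbf j$ and satisfies
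\[
\tilde\bu=\sum_{n=0}^3\sum_\pm\bu_{n\pm i\mu}+\bu_3+O(|r|^{7/2})\ \text{ at }0,\qquad\tilde\bu=O(|r|^2)\ \text{ at }\infty .
\]
Here $\bu_\lambda$ is homogeneous of degree $\lambda$, and $S_0\bu_3=-\mathbf j$. The pair $\bu_3=(f_3,\xi_3)$ is linear in $w$, with $f_3+\xi_3\in\R w$.

For real $\Lambda<0$ put
\[
\bU_\Lambda(r)=\int_0^\infty\sigma^{-\Lambda-1}e^{-\sigma}\tilde\bu(\sigma r)\,d\sigma,
\]
and define $k_\Lambda$ from $k$ in the same way. Integration by parts and the homogeneity of $S_0$ give
\begin{equation}\label{sup}
\begin{aligned}
(\Lambda-\sD)\bU_\Lambda&=-\bU_{\Lambda-1},\\
S_0\bU_\Lambda+(\Lambda-\sD)I\bU_\Lambda&=(0,k_{\Lambda-1})-\Gamma(3-\Lambda)\mathbf j .
\end{aligned}
\end{equation}
Each term $\bu_\lambda$ of the expansion contributes $\Gamma(\lambda-\Lambda)\bu_\lambda$ to $\bU_\Lambda$. So $\bU_\Lambda-\Gamma(3-\Lambda)\bu_3$ continues analytically along the real axis to $\Lambda=3$. Call its value there $\bU$. From \eqref{sup} we get
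\begin{equation}\label{Ueq}
(3-\sD)\bU=\bu_3-\bU_2,\qquad(S_0+T_0)\bU=(0,k_2)+I\bu_3 .
\end{equation}

Substitute $s=\sigma r$ in the integral and keep $s$ on a fixed ray of the closed sector. This extends $\bU$ holomorphically to $|\arg r|<2\pi/3$. \emph{In particular $\bU$ is holomorphic at the stagnation point.} The following bounds hold in a sector larger than $|\arg r|\le\pi/6$, and so they hold with derivatives. At $0$,
\[
\bU=\be+O(|r|),\qquad\be=\sum_\pm\Gamma(\pm i\mu-3)\bu_{\pm i\mu}\in\cE .
\]
At infinity, splitting the integral at $\sigma=1/|r|$ gives $\bU_2=O(|r|^2\log|r|)$. Integrating the first equation in \eqref{Ueq}, we find
\[
\bU=-\bu_3\log r+\mathbf c\,w+O(|r|^2\log|r|),\qquad\mathbf c\in\C^2 .
\]
Since $f_3+\xi_3\in\R w$, the difference $\bU-\be$ is a pair \eqref{param} plus an element of $X_0'$. It therefore defines some $x\in X_0$.

By \eqref{Ueq}, the function $L_0x+(3-\sD)I\be-(0,k_2)$ is a real combination of $(w,0)$ and $(0,w)$. It also lies in $Y_0$, because $k_2=O(\tau^2)$ and $k_2$ is holomorphic on $D$. So it vanishes:
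\begin{equation}\label{solved}
L_0x+(3-\sD)I\be=(0,k_2).
\end{equation}
The operator $3-\sD$ is a bijection of $I\cE$. Taking $k=0$ and the second part of Lemma \ref{lem:modes}, we obtain $\Ran L_0\cap I\cE\ne\{0\}$.

\textbf{Step 3: density.} Let $\mathcal G$ be the class of real functions whose Mellin transforms on the two rays are entire, with Gaussian decay in vertical strips. The map $k\mapsto k_2$ is the Mellin multiplier $\Gamma(\lambda-2)$. So every $h\in\mathcal G$ equals $k_2$ for some $k$ as in Lemma \ref{lem:modes}, and $(0,h)\in\Ran L_0+I\cE$ by \eqref{solved}. Taking $f=0$ and $\chi=|\tau|h/\sqrt3$, we also have $(h,\tilde h)\in\Ran L_0$ for some $\tilde h\in\mathcal G$. Thus $\Ran L_0+I\cE$ contains $\mathcal G^2$.

Finally, every element of $Y_0$ is a bounded pointwise limit of elements of $\mathcal G^2$. Cut it off near $0$ and $\infty$, and convolve with $\sqrt{n/\pi}\,e^{-nx^2}$ in the variable $x=\log|w|$. At a point of $\overline D$, move the contour to a graph of slope at most $\frac12$ which passes through that point and stays in $\Gamma$. On it the Gaussian is still an approximate identity. So the error is $O(n^{-1/4})$ and the derivative is $O(n^{1/4})$, which gives uniform $C^{1/2}$ bounds. By Step 1 the proof is complete. \qed

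\section{Proof of Theorem \ref{thm:prof}}\label{sec:glue}

By Proposition \ref{prop:outer}, $\Ran L_0$ has codimension at most one. Suppose first that the codimension is one. Let $\mathfrak l$ be a bounded functional with kernel $\Ran L_0$. It does not vanish on $I\cE$. Cutting off an element of $I\cE$ close to $0$, we find $h^\sharp\in Y_0$ which vanishes near $0$ and has $\mathfrak l(h^\sharp)=1$. If $L_0$ is onto, we omit $h^\sharp$ and $s$ below, and Step 2 gives a solution for every small $\ell$.

\textbf{Step 1: a uniform right inverse.} We claim that for small $\ell$ the operator
\[
X_\ell\times\R\to Y_\ell,\qquad(x,s)\mapsto L_\ell x-sh^\sharp,
\]
has a right inverse bounded uniformly in $\ell$.

Choose even cutoffs $\zeta_0,\zeta_1,\zeta_2$, equal to $1$ near $0$. They drop to $0$ in the ranges $|w|\in[\ell^{1/2},2\ell^{1/2}]$, $[\ell^{1/3},\ell^{1/4}]$ and $[\ell^{3/4},\ell^{2/3}]$ respectively. We take $\zeta_1,\zeta_2$ to be functions of $\log|w|/\log\ell$, so that their scale invariant derivatives are $O(1/|\log\ell|)$.

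Given $h\in Y_\ell$, solve $S_\ell\bu_1=\zeta_0h$ by Proposition \ref{prop:inner}(2). By scaling, $\|\bu_1\|_{1,\vr^{1/6}}\lesssim\|h\|$ on $\R$. Solve $L_0x_2-sh^\sharp=(1-\zeta_0)h$ by Proposition \ref{prop:outer}, and let $\bu_2$ be the component of $x_2$ in $X_0'$. Let $x\in X_\ell$ have the same parameters as $x_2$, and the component
\[
\Pp_\ell\big(\zeta_1\bu_1+(1-\zeta_2)\bu_2\big)
\]
in $X_\ell'$. Then $L_\ell x-sh^\sharp-h$ consists of three kinds of errors.
\begin{itemize}
\item Derivatives of $\zeta_1,\zeta_2$ and their commutators with $\Pp_\ell$ contribute $O(\|h\|/|\log\ell|)$, by Lemma \ref{lem:comm}.
\item On the support of $\zeta_1$, the operator $T_\ell$ has relative size $\vr^{1/3}\lesssim\ell^{1/12}$.
\item On the support of $1-\zeta_2$, the coefficients of $L_\ell$ and $L_0$ differ by a relative amount $\ell/|w|\le\ell^{1/4}$, by Proposition \ref{prop:inner}(1). On the support of $\zeta_2$, the parameters contribute only $O(\vr^{2/3})$.
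\end{itemize}
All of these are $o(1)\|h\|$ in $Y_\ell$, and a Neumann series proves the claim.

For $\ell>0$ the spaces do not depend on $\ell$, their norms vary continuously, and $\cF_\ell$ is continuous in $\ell$. Combining approximate right inverses by a partition of unity in $\ell$, we may assume that the right inverse is continuous in $\ell$.

\textbf{Step 2: the nonlinear problem.} By Lemma \ref{lem:nonlin} and the contraction principle, there are $x_\ell,s_\ell$, continuous in $\ell$, with
\begin{equation}\label{glued}
\cF_\ell(x_\ell)=s_\ell h^\sharp,\qquad\|x_\ell\|+|s_\ell|\lesssim\ell .
\end{equation}
The nonlinear part of $\cF_\ell(x_\ell)$ is $O(\ell^{7/6})$.

Let $\ell\to0$ along a sequence on which $\be_1(\cdot/\ell)$ equals a fixed $\be\in\cE$. Along a subsequence, $x_\ell/\ell\to x\in X_0$ locally in $C^1$ away from $0$, and $s_\ell/\ell\to s$. By \eqref{F0} and \eqref{glued},
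\[
L_0x+3I\be=sh^\sharp,\qquad\text{so}\qquad s=3\,\mathfrak l(I\be).
\]
Dilation multiplies the coefficient $c\neq0$ of $\be_1$ by $\ell^{-i\mu/3}$. So $\mathfrak l(I\be)$ takes both signs, and $s_\ell$ changes sign infinitely often as $\ell\to0$. Fix a very small zero $\ell$ of $s_\ell$. Then \eqref{ansatz} solves \eqref{prof}. From now on we call the variable $y$.

\textbf{Step 3: properties of the solution.} The parameters are $O(\ell)$. By \eqref{ansatz}, on $\overline{P_-}\cup\overline D$ we have
\[
Z'=E^{a_1}Z_\ell'(1+O(\ell^{1/6})),\qquad F'=E^{a_2}(1+O(\ell^{1/6})).
\]
At infinity, $Z'$ is a constant times $(iy)^{p-1}(1+o(1))$. This gives (1) for $R_*=1/Z'$.

The function $B=(\beta Z-\bar V)/Z'$ is real because $\mathcal K=0$. On $\Gamma$,
\[
B=3y-q_\ell^2+O(\ell^{1/6})(\vr^{2/3}+\vr).
\]
Here $q_\ell^2\approx\vr^{2/3}$, and $q_\ell^2=3y^{2/3}(1+O(\ell/|y|))$ for $|y|\ge\ell$. So $B$ has no real zero outside $D$. In $D$ it is uniformly close to $3y-3y^{2/3}$, which gives (2).

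Let
\[
Q=|\beta|^2|Z|^2-2(2\Rea\beta-1)\Rea F-2G\Ima Z .
\]
The equations \eqref{prof} say that $|\bar V-\beta Z|^2=Q$ and $(V-\bar\beta\bar Z)Z'=(\bar V-\beta Z)\bar Z'$. Away from $y_0$ they can be solved for $(Z',F')$:
\[
Z'=\frac{(\bar V-\beta Z)^2\bar Z'}Q,\qquad\frac{F'}{Z'}=\frac{\bar\beta\bar Z\bar V-2(2\Rea\beta-1)\Rea F-2G\Ima Z}{\bar V-\beta Z}.
\]
Apply Lemma \ref{lem:refl} at each real point outside $D$. For large $|y|$, first divide the variable, $Z$ and $F$ by $|y|$, $|Z(y)|$ and $|F(y)|$. The hypotheses then hold uniformly, since $|V|=o(|Z|)$ and $|Z|+|F|=o(|Z|^2)$, while $|Z|=o(|F|)$. Hence $R_*$ and $V$ are holomorphic and $O(\jp y^{0.35})$ in a cone.

It remains to verify \eqref{sys}. Put $b_*=\nu y-B$. The function $b_*-\bar VR_*=\nu y-\beta Z/Z'$ is holomorphic and $O(\jp y^{5/6})$. By Liouville's theorem,
\begin{equation}\label{bstar}
b_*=b_0+2\Rea(1-\Pp_1)(\bar VR_*),\qquad b_0\in\R .
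\end{equation}
The function $\Psi=(2\Rea\beta-1)F-\beta VZ-iGZ$ is holomorphic and $O(\jp y^{0.9})$, and $\Rea\Psi=-\frac12|V|^2$. So $\Psi'=-\Pp_H(|V|^2)'$, and $A_*=i\bar VV'+i\Psi'$ equals $2\Rea\Pp_A(i\bar VV')$.

Define $z_0$ by $\beta(\beta-1)z_0=iG$, and let $V_*=V+\bar\beta\bar z_0$. Adding a constant to $V$ changes neither \eqref{bstar} nor the last formula for $A_*$. By the definitions of $B$ and $\Psi$,
\[
\beta(Z+z_0)-BZ'=\bar V_*,\qquad(\bar\beta-1)V_*-BV_*'=-iA_*R_* .
\]
These are the equations $Z_t+bZ'=\bar V$ and $V_t+bV'=-iAR$ for the self-similar solution. Differentiating the first gives the equation for $R$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:blow}

Fix a profile $u_*=(R_*,V_*)$ from Theorem \ref{thm:prof}, with $\ep$ small. Constants may now depend on the profile, unless they are called universal. We construct a solution on $0<t\le1$ which blows up as $t\to0$, and reverse time at the end.

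\subsection{Similarity variables}
We work in a freely falling frame, with a small gravity $g_0\ge0$. This removes the constant $ig$ from the equation for $V$ in \eqref{sys}, while $A$ still contains $g_0$. Let
\[
s=-\log t,\qquad y=w/t^\nu,\qquad R=t^{\nu-\beta}\hat R,\qquad V=t^{\bar\beta-1}\hat V .
\]
Then $u=(\hat R,\hat V)$ solves
\begin{equation}\label{ss}
\partial_su=\mathcal V(u)+(0,ig_0e^{-\gamma s}\hat R),\qquad\gamma=\nu+2-2\Rea\beta>\tfrac12,
\end{equation}
where, dropping the hats,
\begin{gather*}
\mathcal V(u)=\big((\nu-\beta)R-(\nu y-b)R'-(b'-R\bar V')R,\ \ (\bar\beta-1)V-(\nu y-b)V'+iAR\big),\\
b=b_0+2\Rea(1-\Pp_1)(\bar VR),\qquad A=2\Rea\Pp_A(i\bar VV').
\end{gather*}
We have $\mathcal V(u_*)=0$. By \eqref{hol}, $\mathcal V$ maps holomorphic pairs to holomorphic pairs.

\subsection{The domain and the spaces}
By \eqref{bstar}, $B=\nu y+O(\jp y^{0.7})$ in the intersection of a cone with its conjugate. Let $\delta=1/100$ and
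\[
h_0(x)=\jp x+\jp x^{1-\delta},\qquad h(x)=\frac{B(x)}{x-y_0}\,h_0(x-y_0)\approx\jp x .
\]
Since $h_0-xh_0'\gtrsim\jp x^{1-\delta}$, we have $(B'h-Bh')/h\gtrsim\jp x^{-\delta}$. For small $\rho>0$ let
\[
\Sigma=\{|\Ima y|<\rho\,h(\Rea y)\},\qquad d(y)=1-\frac{|\Ima y|}{\rho\,h(\Rea y)} .
\]
We take $\rho$ so small that $\Sigma$ lies well inside the cone of the profile. Let $\phi_s$ be the flow of $\dot y=-B(y)$. Along it, Taylor's formula gives
\[
\frac d{ds}\log(1-d)=-\frac{B'h-Bh'}h+O(\rho^2\jp y^{-0.3})\le-c\jp y^{-\delta}.
\]
Hence $\phi_s$ maps $\Sigma$ into itself for $s\ge0$, the function $d$ increases along the flow, and
\begin{equation}\label{gain}
d(\phi_sy)\gtrsim d(y)+s\jp y^{-\delta},\qquad0\le s\le1 .
\end{equation}

For $v$ holomorphic on $\Sigma$ let $|v|_{m,\alpha}=\sup_\Sigma\jp y^{-m}d^\alpha|v|$. Cauchy's estimate gives $|v'|_{m-1,\alpha+1}\lesssim|v|_{m,\alpha}$.

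For $y$ in the lower half of $\Sigma$ we can compute $\Pp_Hv(y)$ on the curve $d=\frac34$ in the upper half, and symmetrically for $\Pp_A$. These curves are at distance $\gtrsim\jp y$ from $y$. It follows that $\Pp_H$ and $\Pp_A$ are bounded in $|\cdot|_{m,\alpha}$ for $-1<m<0$, and that $\Pp_1$ is bounded for $0<m<1$.

Set $(m_1,m_2)=(0.4,0.45)$ and $(\alpha_1,\alpha_2)=(\frac34,\frac14)$. For pairs which are holomorphic on $\Sigma$, define
\[
\|v\|_{\cX}=\sum_j|v_j|_{m_j,0}+|v_j'|_{m_j-1,\alpha_j},\qquad\|k\|_{\cY}=\sum_j|k_j|_{m_j-2\delta,\alpha_j}.
\]
In $\cX$ we also require that the suprema over $|y|>M$ tend to $0$ as $M\to\infty$. Let $\cH\subset\cX$ be the closed subspace where $\Pp_1v=v$. Note that $u_*\in\cH$.

For $u\in\cH$ we have
\begin{equation}\label{bA}
|b|\lesssim\jp y^{0.85},\qquad|b'|\lesssim\jp y^{-0.15}d^{-3/4},\qquad|A|\lesssim\jp y^{-0.1}d^{-1/4}.
\end{equation}
So the cubic terms of $\mathcal V$ are $O(\jp y^{0.3}d^{-\alpha_j})$, and they define a bounded trilinear map $\cH^3\to\cY$. The map $u\mapsto(0,iR)$ is also bounded from $\cH$ to $\cY$.

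\subsection{The linearized flow}
Write $D\mathcal V(u_*)=\cL_0+\cL_1$, where $M_0$ is a large constant and
\[
\cL_0=-B\partial_y+\operatorname{diag}(\nu-\beta,\ \bar\beta-1)-\frac{M_0}{1+y^2}.
\]
The operator $\cL_1$ is of lower order:
\begin{equation}\label{L1}
|(\cL_1v)_j|_{m_j-2\delta,\,\alpha_j-1/4}\lesssim\|v\|_{\cX},\qquad v\in\cH .
\end{equation}
The decay in $y$ follows from \eqref{bA}. For the power of $d$, the only dangerous terms are the derivative of $(1-\Pp_1)(\bar V_*v_1)$ in the first component, $\Pp_A(\bar V_*v_2')$ in the second, and their conjugates. In these we move the contour into $P_-$, beyond $\Sigma$. This is possible because $v$ is holomorphic in $P_-$ and $\bar V_*$ is holomorphic in a larger region than $\Sigma$. So they carry no negative power of $d$. The remaining derivative of $v$ is $\bar v_2'$ in the first component, which costs only $d^{-1/4}$.

\begin{lem}\label{lem:lin}
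Let $v(0)\in\cH$, and let $k(s)$ be holomorphic and bounded in $\cY$. Then $\partial_sv=D\mathcal V(u_*)v+k$ has a unique bounded solution in $\cH$ on $[0,1]$, and
\[
\sup_s\|v(s)\|_{\cX}\lesssim\|v(0)\|_{\cX}+\sup_s\|k(s)\|_{\cY}.
\]
For $k=0$, the map $\mathcal S:v(0)\mapsto v(1)$ has essential spectral radius at most $e^{-1/10}$ on $\cH$.
\end{lem}

\begin{proof}
The semigroup $e^{s\cL_0}$ is composition with $\phi_s$, times an explicit multiplier. Along $\phi_s$, the quantity $\log\jp y$ decreases at the rate $\nu+O(\jp y^{-0.3})$. Also $B'=\nu+O(\jp y^{-0.3})$, and $\Rea(1+y^2)^{-1}\gtrsim\jp y^{-2}$ on $\Sigma$. Both $\Rea(\nu-\beta)-\nu m_1$ and $\Rea\beta-1-\nu m_2$ are less than $-0.18$. Choosing $M_0$ large, and estimating first $v$ and then $v'$ along the flow, we get
\begin{equation}\label{decay}
\|e^{s\cL_0}\|_{\cX\to\cX}\lesssim e^{-s/10}.
\end{equation}

For $0<\alpha<1$ we have
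\[
\int_0^1(d+s\jp y^{-\delta})^{-\alpha}\,ds\lesssim\jp y^\delta,\qquad\int_0^1(d+s\jp y^{-\delta})^{-1-\alpha}\,ds\lesssim\jp y^\delta d^{-\alpha}.
\]
By \eqref{gain} and Cauchy's estimate, the Duhamel integral $\int_0^se^{(s-s')\cL_0}k\,ds'$ is therefore bounded in $\cX$ by $\sup\|k\|_{\cY}$.

If $k$ satisfies the better bound in \eqref{L1}, the same computation bounds this integral by $O(s^{1/8})$ in the stronger norm where $m_j,\alpha_j$ are replaced by $m_j-\delta,\alpha_j-\frac18$. By Montel's theorem, bounded sets in that norm are precompact in $\cX$. Hence we can solve
\[
\partial_sv=\cL_0v+\cL_1\Pp_1v+k
\]
in $\cX$ by iteration, and for $k=0$ the solution operator differs from $e^{s\cL_0}$ by a compact operator. By \eqref{decay}, its essential spectral radius at $s=1$ is at most $e^{-1/10}$.

It remains to see that $\cH$ is preserved. Since $(\cL_0+\cL_1)\Pp_1v$ and $k$ are holomorphic, $n=(1-\Pp_1)v$ solves $\partial_sn=(1-\Pp_1)\cL_0n$ with $n(0)=0$. For $\eta<\eta'\le\frac12$, this operator has norm $O(1/(\eta'-\eta))$ between the weighted supremum norms on $\{d>\eta\}$ and $\{d>\eta'\}$. Iterating the integral equation as in the Cauchy--Kovalevskaya theorem gives $n=0$ on $\{d>\frac12\}$ for a short fixed time. Then $n=0$ on $\Sigma$ by analyticity, and we repeat.
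\end{proof}

\begin{prop}\label{prop:stable}
There exist $\kappa_0>0$ and a finite dimensional space $W\subset\cH$ of functions which are $O(\jp y^{-2})$, with the following property. If $u^0\in\cH$ and $\eta=\|u^0-u_*\|_{\cX}+g_0$ is small, then there is $\omega\in W$ such that \eqref{ss} has a solution on $[0,\infty)$ with
\[
u(0)=u^0+\omega,\qquad\|\omega\|_{\cX}+\sup_{s\ge0}e^{\kappa_0s}\|u(s)-u_*\|_{\cX}\lesssim\eta .
\]
\end{prop}

\begin{proof}
Choose $0<\kappa_0<\frac1{10}$ such that $\mathcal S$ has no spectrum on $|z|=e^{-\kappa_0}$. The spectral projection $\pi$ for $|z|>e^{-\kappa_0}$ has finite rank. For $v\in\cH$ we have $(1+iy/L)^{-3}v\to v$ in $\cH$ as $L\to\infty$. So we can choose $W$ such that $\pi:W\to\Ran\pi$ is bijective.

Consider the equation of Lemma \ref{lem:lin} with $\|k(s)\|_{\cY}\lesssim e^{-\kappa_0s}$ and $v(0)=u^0-u_*+\omega$. We have $v(n+1)=\mathcal Sv(n)+\tilde k_n$, with $\|\tilde k_n\|_{\cX}\lesssim e^{-\kappa_0n}$. Determine $\omega\in W$ by
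\[
\pi v(0)=-\sum_{n\ge0}\mathcal S^{-n-1}\pi\tilde k_n .
\]
Then
\[
\|\omega\|_{\cX}+\sup_se^{\kappa_0s}\|v(s)\|_{\cX}\lesssim\|u^0-u_*\|_{\cX}+\sup_se^{\kappa_0s}\|k(s)\|_{\cY},
\]
and $(\omega,v)$ depends linearly on $(u^0-u_*,k)$. Now take for $k$ the quadratic and cubic terms of $\mathcal V(u_*+v)$, together with the gravity term. By \eqref{bA} and $\gamma>\kappa_0$, the contraction principle applies.
\end{proof}

\subsection{The finite energy solution}
For large $L$ let
\[
\psi_L(y)=-\frac{iL}2\big(1-(1+iy/L)^{-2}\big).
\]
This map sends $P_-$ into $P_-$, and $|\psi_L(y)|\approx\min(|y|,L)$ on $\overline{P_-}$. We have $\psi_L(y)=y(1+O(y/L))$ near $0$ and $\psi_L=-iL/2+O(y^{-2})$ at infinity. It sends a fixed thin cone into the cone of the profile, and we may assume that $\Sigma$ lies well inside this thin cone.

Hence $u^0=u_*\circ\psi_L$ is $O(\jp y^{0.35})$ uniformly in $L$, and $u^0\to u_*$ in $\cH$ as $L\to\infty$. Apply Proposition \ref{prop:stable} with $L$ large. Take $g_0=0$ if $g=0$, and $g_0>0$ small otherwise. The data equal a constant $(R_\infty,V_\infty)$ plus $O(y^{-2})$, with $R_\infty\ne0$. We return to the variables $(w,t)$.

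\textbf{Step 1: decay at infinity.} Let
\[
\tilde R=R-R_\infty,\qquad\tilde V=V-V_\infty+ig_0R_\infty(t-1).
\]
The functions $b$ and $A$ do not change when a constant is added to $V$. Defining $U$ and $\Pi$ with $\tilde V$, we get as in \eqref{hol}
\[
\partial_t\tilde R=U'R-U\tilde R',\qquad\partial_t\tilde V=-U\tilde V'-i(\Pi-g_0)R-ig_0\tilde R .
\]
Fix an interval $[t_1,1]$. Suppose that $\tilde R,\tilde V=O(\jp w^a)$ in a cone, with $-1<a<\frac12$ and $a\neq0$, and let $a_+=\max(a,0)$. In a smaller cone, $U$ is a bounded function of $t$ plus $O(\jp w^{a+a_+})$, and $\Pi-g_0=O(\jp w^{a+a_+-1})$. Integrating the first equation and then the second improves $a$ to $a+2a_+-1$. Starting from $a=0.45$, we obtain $0.35$, $0.05$, $-0.85$ and $-1.85$.

The pair $(R/R_\infty,\bar R_\infty\tilde V)$ now solves \eqref{sys} with gravity $g_0|R_\infty|^2$, up to a real function of $t$ in $b$. We remove that function by a translation of $w$ when defining $Z$. Once we know that $R\ne0$, the decay and Cauchy's estimates give part (1) of the theorem. In particular $F'=O(\jp w^{-3/2})$, so the kinetic energy is finite.

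\textbf{Step 2: comparison with the profile.} Put
\[
R^\circ(w,t)=t^{\nu-\beta}R_*\big(\psi_L(w)/t^\nu\big).
\]
We claim that for $L$ large and $g_0$ small,
\begin{equation}\label{comp}
|R/R^\circ-1|\le\ep\qquad\text{on }\overline{P_-}\times(0,1].
\end{equation}
By the maximum principle it suffices to consider real $w$. Fix a large $M$. For $|y|\le M$, and also for $t=1$, the ratio tends to $1$ uniformly as $L\to\infty$ and $g_0\to0$. This follows from Proposition \ref{prop:stable}.

For $|y|\ge M$ we follow the real trajectories of \eqref{ss}. By \eqref{bA}, with constants independent of $L$,
\[
\frac{dy}{ds}=\nu y+O(|y|^{0.85}),\qquad\frac{d\hat R}{ds}=\big(\nu-\beta+O(|y|^{-0.15})\big)\hat R .
\]
So $|y|$ grows exponentially, and $w$ and $R$ change only by factors $1+O(M^{-0.15})$ along the whole trajectory. By Theorem \ref{thm:prof}(1), in this region $R^\circ=c_*(i\psi_L(w))^{1-p}(1+o(1))$ as $M\to\infty$, provided that $L\ge M$. Tracing back to $|y|=M$ or to $t=1$ proves \eqref{comp}. In particular $R\neq0$.

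\textbf{Step 3: the chord arc bound.} Fix $t$, and let $\sigma=\min(|w|,L)/t^\nu$. We combine \eqref{comp}, Theorem \ref{thm:prof}(1) and Proposition \ref{prop:inner}. Up to a complex factor which depends only on $t$, on $\R$ we have
\[
|Z'|\approx k(w):=(\ell+\sigma)^{-1/3}(1+\sigma)^{\Rea a_1},\qquad|\arg Z'-\Ima a_1\log(1+\sigma)|\le\tfrac\pi3+C\ep,
\]
where $a_1=p-\frac23$ and the constants are universal.

Let $w_1<w_2$ and $w_3=\max(|w_1|,|w_2|)$. On $[w_1,w_2]$ we have $k(w_3)\le k(w)\le(w_3/|w|)^{1/2}k(w_3)$. Since one endpoint is $\pm w_3$, it follows that
\[
\int_{w_1}^{w_2}|Z'|\log\frac{w_3}{|w|}\,dw\le C\int_{w_1}^{w_2}|Z'|\,dw .
\]
Project $Z(w_2)-Z(w_1)$ onto the direction of angle $\Ima a_1\log(1+\sigma(w_3))$. We obtain
\[
|Z(w_2)-Z(w_1)|\ge\big(\tfrac12-C\ep\big)\int_{w_1}^{w_2}|Z'|\,dw\ge\frac13\int_{w_1}^{w_2}|Z'|\,dw .
\]
So $Z$ is injective on $\R$. As $Z-w$ is bounded, the argument principle shows that $Z$ is univalent. This is part (2).

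\textbf{Step 4: the singularity.} Up to fixed constant factors,
\[
|\nabla u|\circ Z=t^{-1}|\hat R\hat V'|,\qquad|\kappa|=t^{-\Rea\beta}\,|\hat R|\,|\Ima(\hat R'/\hat R)| .
\]
The functions of $y$ on the right are uniformly bounded, and they converge locally to those of the profile. These limits do not vanish identically, since $V_*$ and $\arg R_*$ are not constant. This gives (3), and the first statement of (4) follows from Proposition \ref{prop:stable}.

By \eqref{bA}, on $\R$ we have $|R_t|\lesssim t^{\Rea(\nu-\beta)-1}\jp{w/t^\nu}^{1/4}$, which is integrable at $t=0$. So $R(w,0)$ exists, and it is nonzero for $w\ne0$ by \eqref{comp}. When $w$ is small, the trajectories of Step 2 cross $|y|=M$ at a large time $s$, when $\hat R$ is close to $R_*$. Letting $w\to0$ and then $M\to\infty$ gives $R(w,0)=c_*(iw)^{1-p}(1+o(1))$.

Finally, \eqref{sys} is invariant under $(R,V,g)\mapsto(R(\cdot,\lambda t),\lambda V(\cdot,\lambda t),\lambda^2g)$ for all real $\lambda\neq0$. A suitable $\lambda<0$, followed by a translation in time, gives the prescribed gravity and the interval $[0,T)$. \qed

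\section{Appendix}\label{sec:app}

The following is the standard theory of elliptic problems near conical points. See \cite{Ko67,KMR97} for Sobolev spaces and \cite{MP78} for H\"older spaces. We apply it to the Robin problem, to $\sD^2+\sqrt3\sN$, to $S_0$ and to $(3-\sD)I$. Each of these is a boundary problem for harmonic functions in the sector $|\arg r|<\pi/6$, with constant coefficients in $\log r$.

\begin{prop}\label{prop:kon}
Consider a dilation invariant elliptic boundary problem in a sector, in scale invariant Sobolev or H\"older spaces with the weight $|r|^\gamma$. Suppose that no exponent has real part $\gamma$.
\begin{enumerate}
\item The problem is uniquely solvable. The solutions for two such weights differ by a sum of homogeneous solutions, possibly with powers of $\log r$, whose exponents lie between the weights.
\item An elliptic problem whose coefficients converge, in the scale invariant sense, to those of such a model at each end is Fredholm. Its range is the annihilator of the kernel of the transposed problem in the dual weight.
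\item At such an end, the weight of a solution can be moved across any strip without exponents, as far as the right side allows. If the coefficients converge at a power rate, it can also be moved across exponents. This produces an expansion as in (1), and the boundary term in Green's formula is a nondegenerate pairing between the terms with exponent $\lambda$ and those of the transposed problem with exponent $-\lambda$.
\end{enumerate}
\end{prop}

The next lemma is Lewy's reflection argument \cite{Le52}.

\begin{lem}\label{lem:refl}
Let $u$ be vector valued and holomorphic in the lower half of the unit disc, with $C^{1,1/2}$ norm at most $M$. Suppose that $u'=\mathcal G(u,\bar u,\bar u')$ on the diameter, where $\mathcal G$ is holomorphic and bounded by $M$ within distance $1/M$ of $(u,\bar u,\bar u')(0)$. Then $u$ extends holomorphically to a disc around $0$. The radius and the bound depend only on $M$.
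\end{lem}
\begin{proof}
The functions $\overline{u(\bar w)}$ and $\overline{u'(\bar w)}$ are holomorphic in the upper half disc. Solve the ODE for $u$ there by Picard iteration from $0$. The solution agrees with $u$ on the diameter by uniqueness, and Morera's theorem applies.
\end{proof}

\begin{lem}\label{lem:comm}
Let $\ell>0$ and $m=\vr^\gamma$ with $0<\gamma<1$. Let $\zeta$ be even, with $|(\vr\partial_w)^k\zeta|\le\eta$ for $k=1,2,3$, and constant near $\overline D\cap\R$. Then $[\Pp_\ell,\zeta]h$ is holomorphic on $D$, and
\[
\|[\Pp_\ell,\zeta]h\|_{1,m}\lesssim\eta\sup_\R|h|/m,
\]
uniformly in $\ell$. The same holds for a sum of two such weights.
\end{lem}
\begin{proof}
The kernel of the commutator is
\[
\frac1{2\pi i}\,\frac{w-i\ell}{w'-i\ell}\,\frac{\zeta(w')-\zeta(w)}{w-w'} .
\]
It is holomorphic in $w\in D$. With $\vr'=|w'|+\ell$, the kernel and its first two derivatives $\vr\partial_w$ are bounded by
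\[
C\eta\,\frac\vr{\vr'}\,\frac{1+|\log(\vr/\vr')|}{\vr+\vr'} .
\]
Integrating against $\vr'^{\,\gamma}$ gives the bound.
\end{proof}

\end{document}
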